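\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\Bp}{\mathbf{B}_+}
\newcommand{\pp}[1]{\langle #1^{n-1}\rangle}
\DeclareMathOperator{\Env}{Env}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
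\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\title[Twisted semistability of the cotangent sheaf]{Twisted semistability of the cotangent sheaf and a conjecture of M\"uller}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an $n$-dimensional complex projective variety with log terminal singularities and nef canonical class, and let $H$ be ample. M\"uller conjectured that the slope of any subsheaf of $\Omega_X^{[1]}$ with respect to $K_X^{m-1}\cdot H^{n-m}$ is at most $\frac1m K_X^m\cdot H^{n-m}$. We prove this for all $m$ and $n$, and more generally for log canonical pairs with reduced boundary.

The proof constructs approximate minimal models for divisors $K_X-sL$, where $L$ is the divisor of an arbitrary rational differential form and $0<s<1$. Neither integrability nor a condition on the singularities of the form is required. The models are obtained from a differential inequality for restricted volumes, which rests on the positivity of orbifold cotangent sheaves.
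\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main result}

\subsection{Introduction}

Two classical results bound the subsheaves of the cotangent sheaf of a minimal variety $X$. Miyaoka's generic semipositivity theorem \cite{Miy87} applies to every polarization, and bounds the degree of a subsheaf by the degree of $K_X$. For the polarization given by $K_X$ itself, K\"ahler--Einstein metrics yield the much stronger assertion that the cotangent sheaf is semistable, \cite{Yau78, Eno88, GT22}.

Polarizations that mix $K_X$ with other divisors appear in the Chern class inequalities proposed by Langer \cite[Question~5.4]{Lan02} and by Chan and Leung \cite{CL07}. M\"uller reduced these inequalities to a conjectural slope bound, called \emph{twisted semistability}, that interpolates between the two results above. In this paper we prove his conjecture. All varieties are defined over the complex numbers.

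\subsection{Main result}

We write $\Omega^{[r]}_X$ for the sheaf of reflexive $r$-forms.

\begin{conjecture}[{Twisted semistability, cf.\ Conjecture $(S_m)$ in \cite[Sect.~3]{Mul26}}]\label{conj}
Let $X$ be a log terminal projective variety of dimension $n$ with $K_X$ nef, let $H$ be ample and $1\le m\le n$. Then every non-zero subsheaf $\sE\subseteq\Omega^{[1]}_X$ satisfies
$$
\frac{c_1(\sE)\cdot K_X^{m-1}\cdot H^{n-m}}{\rank\sE}\le\frac{K_X^m\cdot H^{n-m}}{m}.
$$
\end{conjecture}

The cases $m=1$ and $m=n$ are generic semipositivity and semistability. Further cases are shown in \cite{Mul26}, where they give the Chern class inequality attached to the numerical dimension of $X$. The general case is left open there.

\begin{thm}[Slope bound for sheaves of forms]\label{thm:main}
Let $(X,B)$ be a projective log canonical pair of dimension $n$, where $B$ is reduced and $K:=K_X+B$ is nef. Let $1\le m\le n$, and let $H_1,\dots,H_{n-m}$ be nef $\Q$-Cartier divisors. If $r\geq 1$ and $\sA\subseteq\Omega^{[r]}_X(\log B)$ has rank one, then
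$$
c_1(\sA)\cdot K^{m-1}\cdot H_1\cdots H_{n-m}\le\frac{\min\{r,m\}}{m}\,K^m\cdot H_1\cdots H_{n-m}.
$$
In particular, taking $\sA=\det\sE$, Conjecture~\ref{conj} holds.
\end{thm}

\begin{rem}[Sharpness]
Equality holds for $X=V_1\times V_2\times A$ and $\sA=\operatorname{pr}_1^*\omega_{V_1}$, where $V_1$ and $V_2$ are canonically polarized of dimensions $r$ and $m-r$, and $A$ is Abelian.
\end{rem}

\begin{rem}[Chern class inequalities]
By \cite[Thm.~3.6]{Mul26}, Conjecture $(S_m)$ implies the inequality of Langer and Chan--Leung, called $(MY_m)$ in that paper.
\end{rem}

The proof also bounds the base locus of $K-c_1(\sA)$. Write $\sigma_F$ for Nakayama's asymptotic multiplicity along a divisor $F$ over $X$.

\begin{thm}[Multiplicity bound]\label{thm:mult}
In Theorem~\ref{thm:main}, assume that $(X,B)$ is log smooth and that $\sA$ is saturated. Then $\sigma_F\bigl(K-c_1(\sA)\bigr)$ is at most the order to which a local generator of $\sA$ vanishes along $F$, as a section of $\Omega^r(\log F)$.
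\end{thm}

\subsection{Outline of the paper}

Part~\ref{P1} collects facts on volumes and on the divisor $L$ of a rational form. The main input is the positivity theorem of Campana and P\u{a}un \cite{CP19}, which we apply on the boundary components of a dlt pair.

In Part~\ref{P3} we prove the desired inequality under the assumption that $K-L$ is nef. That statement no longer involves the canonical class, so it can be used on a complete intersection of dimension $m$.

In general $K-L$ is not nef, and one would like to pass to a minimal model of $K-sL$. If the form defines a foliation, this is an adjoint foliated divisor, for which a minimal model theory has been developed in low dimension and for algebraically integrable foliations; see \cite{CHL24, CS26}. A destabilizing subsheaf need not define a foliation, and we have no control over its singularities. In Part~\ref{P2}, which is the core of the paper, we therefore construct approximate minimal models.

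The idea is to start from a Fujita approximation of $K-tL$ and to run the \emph{ordinary} minimal model program with scaling. The unwanted divisors that are still present at time $y$ have a weighted restricted volume $h(y)$. In the limit of good approximations, $h(y)=O(y)$. On the other hand, positivity along the boundary shows that $h$ grows no faster than $y^{t(n-1)}$. For small $t$ this forces $h=0$. The resulting models improve the growth estimate, and iteration reaches every $t<1$. From minimal model theory we use only \cite{BCHM}.

\part{FORMS AND THEIR DIVISORS}\label{P1}

\section{Envelopes and volumes}

Throughout Parts~\ref{P1} and \ref{P2} we fix a function field of dimension $n\ge2$. A \emph{model} is a normal projective variety with this function field. Divisors have rational coefficients. Parameters are rational, except when we differentiate with respect to them.

\begin{notation}[b-divisors]
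By a \emph{b-divisor} we mean any real-valued function $\bR$ on the set of prime divisors that lie on some model. We set $\bR^+:=\max\{\bR,0\}$. The \emph{trace} $\bR_Y$ is the restriction of $\bR$ to the prime divisors of the model $Y$. A $\Q$-Cartier divisor on a model is identified with its pull-backs, and thus defines a b-divisor.

Inequalities are meant at all prime divisors. If we say that an inequality holds \emph{on $Y$}, we mean only the prime divisors of $Y$.
\end{notation}

\begin{defn}[Envelope]
A divisor $P$ is \emph{principal} if $P\sim_\Q0$. The envelope of a b-divisor is the pointwise supremum
$\Env(\bR):=\sup\{P\mid P\text{ principal},\ P\le\bR\}$.
\end{defn}

If $D$ is big, then $\Env(D)(F)=D(F)-\sigma_F(D)$. If $D$ is semiample, then $\Env(D)=D$.

We use the following results of \cite{BFJ} without further mention. On the big cone of a smooth model, $\vol^{1/n}$ is concave and $\vol$ is $\mathcal C^1$, with derivative $n\pp{D}$ at $D$. The curve class $\pp D$ is non-negative on pseudo-effective divisors, and $D\cdot\pp D=\vol(D)$. For a prime divisor $E$, the number $E\cdot\pp D$ vanishes if $E$ lies in the augmented base locus $\Bp(D)$, and equals the restricted volume $\vol_{X|E}(D)>0$ otherwise.

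\begin{lem}[{Uniform approximation, cf.\ \cite[Thm.~11.2.21]{Laz}}]\label{lem:approx}
Let $D$ be big on a smooth model $X$, and let $jM_j$ be the moving part of $|jD|$ on a resolution. There is an effective divisor $W$ on $X$ such that
$$
0\le\Env(D)-M_j\le W/j
$$
for all sufficiently divisible $j$. Given a prime divisor $E\not\subseteq\Bp(D)$, we may assume that $W(E)=0$.
\end{lem}
\begin{proof}
Choose an integral divisor $G$ such that $\mathcal J(\|kD\|)\otimes\sO_X(kD+G)$ is globally generated whenever $kD$ is integral, \cite[Cor.~11.2.13]{Laz}. Choose $W\in|j_0D-G|$ not containing $E$. The base ideal of $|jD|$ then contains $\mathcal J(\|(j-j_0)D\|)\cdot\sO_X(-W)$. By subadditivity, this multiplier ideal has order at most $(j-j_0)\sigma_F(D)$ along any $F$.
\end{proof}

\begin{rem}[Minimal models]\label{rem:mmp}
Let $(X,\Delta+G)$ be log smooth and dlt, with $G$ ample and $K_X+\Delta+G$ big. Then $\Delta+G$ is $\Q$-linearly equivalent to a big klt boundary. By \cite[Cor.~1.4.2]{BCHM}, the minimal model program with scaling terminates. All its models are $\Q$-factorial and dlt. On the last one, the transform of $K_X+\Delta+G$ is semiample and equals $\Env(K_X+\Delta+G)$.
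\end{rem}

\section{The divisor of a rational form}

\subsection{Definition and birational behavior}

We measure the order of a form with respect to a fractional boundary, as in the theory of adapted differentials; compare the defect divisors of \cite[Sect.~4]{JK11}.

\begin{defn}[Divisor of a form]
Let $V$ be normal, let $C$ be a divisor with coefficients in $[0,1]$, and let $\zeta\ne0$ be a rational $p$-form. At a general point of a prime divisor $F\subset V$, choose coordinates $u,z_2,z_3,\dots$ with $F=\{u=0\}$. The coefficient of $\ddiv_C(\zeta)$ at $F$ is the largest $l$ such that $u^{-l}\zeta$ has bounded coefficients with respect to the wedge products of $u^{-C(F)}du,dz_2,dz_3,\dots$. If $C(F)=1$, we call $l$ the \emph{logarithmic order} of $\zeta$ along $F$.
\end{defn}

\begin{notation}
For the rest of Parts~\ref{P1} and \ref{P2}, fix a rational $n$-form $\omega\neq0$ and a rational $r$-form $\xi\ne0$. Let $\bK(F)$ and $\bL(F)$ be their logarithmic orders along $F$. If $B$ is a reduced divisor on a model $X$, write
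$$
K_B:=\ddiv_B(\omega)=K_X+B,\qquad L_B:=\ddiv_B(\xi).
$$
\end{notation}

\begin{lem}\label{lem:compare}
Let $(X,B)$ be log smooth, and let $I$ be the ideal generated by the coefficients of $\xi$ as a section of $\Omega^r_X(\log B)(-L_B)$. Then $I$ is trivial in codimension one, $\bK\ge K_B$, and
$$
\ord I\le\bL-L_B\le\ord I+(\bK-K_B).
$$
\end{lem}
\begin{proof}
The first assertion holds by definition of $L_B$. At the generic point of $F$, the pull-back of $\Omega^1_X(\log B)$ is a submodule of $\Omega^1(\log F)$. Its elementary divisors have non-negative orders, with sum $(\bK-K_B)(F)$. Now take $r$-th exterior powers.
\end{proof}

\begin{lem}\label{lem:ext}
If $(Y,\Delta)$ is a log canonical model with $\Delta$ reduced and $L_\Delta$ is $\Q$-Cartier, then $L_\Delta\le\bL$.
\end{lem}
\begin{proof}
Here ``log canonical'' refers only to the singularities, and the question is local on $Y$. Take a finite cover $\gamma$, \'etale in codimension one, such that $\gamma^*L_\Delta=\ddiv(f)$. The induced pair is log canonical, and $\gamma^*\xi/f$ is a reflexive logarithmic form. By \cite[Thm.~1.5]{GKKP}, it has at most logarithmic poles on every log resolution. Under a finite cover, logarithmic orders are multiplied by the ramification index. The claim follows.
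\end{proof}

\subsection{Positivity}

\begin{prop}[Campana--P\u{a}un]\label{prop:CP}
Let $(V,C)$ be a projective log canonical pair with $K_V+C$ pseudo-effective, and let $\zeta\neq0$ be a rational $p$-form. If $L\le\ddiv_C(\zeta)$ on $V$ and $L$ is $\Q$-Cartier, then $K_V+C-L$ is pseudo-effective.
\end{prop}
\begin{proof}
Pass to a log resolution and give all exceptional divisors the coefficient one. The log canonical divisor remains pseudo-effective, and the conclusion descends to $V$. We may thus assume that $(V,C)$ is log smooth and $L=\ddiv_C(\zeta)$.

Let $\gamma$ be an adapted Kawamata cover and $\mathcal V$ the orbifold cotangent bundle on it, so that $\det\mathcal V=\gamma^*(K_V+C)$. By \cite[Thm.~1.3]{CP19}, every quotient of a tensor power of $\mathcal V$ has non-negative degree on $\gamma^*\alpha$, for each movable class $\alpha$ on $V$. Wedging with $\gamma^*\zeta$ gives a non-zero map $\bigwedge^{\dim V-p}\mathcal V\to\sO\bigl(\gamma^*(K_V+C-L)\bigr)$. Hence $(K_V+C-L)\cdot\alpha\ge0$, and we conclude by \cite{BDPP}.
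\end{proof}

\begin{cor}[Positivity along the boundary]\label{cor:boundary}
Let $Y$ be a $\Q$-factorial model and $(Y,\Delta+G)$ a dlt pair, with $\Delta$ reduced and $G\ge0$. Let $E$ be a component of $\Delta$. If $(K_\Delta+G)|_E$ is pseudo-effective, then so is $(K_\Delta+G-L_\Delta)|_E$.
\end{cor}
\begin{proof}
By adjunction, $E$ is normal and $(K_\Delta+G)|_E=K_E+C$ with $(E,C)$ log canonical. After multiplying $\xi$ by a rational function, we have $L_\Delta(E)=0$. Let $\zeta$ be the residue of $\xi$ along $E$ if this is non-zero, and the restriction of $\xi$ to $E$ otherwise. Then $\zeta\ne0$. By Proposition~\ref{prop:CP}, it suffices to show that $L_\Delta|_E\le\ddiv_C(\zeta)$.

Near a general point of a prime divisor $F\subset E$, the pair $(Y,\Delta)$ has a smooth chart, \'etale in codimension one, with coordinates $z,x,\dots$, where $E=\{z=0\}$ and $F=\{z=x=0\}$; see \cite[Sect.~9]{GKKP}. There are two cases. Either $Y$ is smooth, $\Delta=\{zx=0\}$ and $C(F)=1$, or the chart is a cyclic cover of some order $k\ge1$, with $\Delta=\{z=0\}$ and $C(F)\ge1-1/k$. In the second case, $u=x^k$ is an equation of $F$ in $E$.

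Let $f$ be an equation of $L_\Delta$ in the chart. Then $\xi/f$ is a logarithmic form. So $\zeta/(f|_{z=0})$ is logarithmic along $x=0$ in the first case, and holomorphic in the second. Since $dx=\frac1ku^{1/k-1}du$, this is the required inequality at $F$.
\end{proof}

\part{APPROXIMATE MINIMAL MODELS}\label{P2}

\section{The barrier property}

\begin{notation}
A triple $(X,B,\Theta)$ is \emph{admissible} if $X$ is a smooth model, $B$ is a reduced snc divisor, $\Theta$ is ample and $K_B+\Theta$ is big. We write
$$
D_t:=K_B+\Theta-tL_B .
$$
Proposition~\ref{prop:CP}, applied to the sum of $B$ and a general member of $|(1-\varepsilon)\Theta|_\Q$, shows that $D_t$ is big for $0\le t\le1$.
\end{notation}

The following property says that a certain envelope does not change if the upper bound defining it is raised by $\bN^+$.

\begin{defn}[Barrier property]\label{def:barrier}
Let $0<t<1$. Consider an admissible triple, a divisor $D\ge D_t$ on $X$ and a number $0<y<1$. Set
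$$
\bQ:=\Env(D),\qquad\bO:=(1-y)\bQ+y(\bK+\Theta),\qquad\bN:=\bK+\Theta-t\bL-\bQ .
$$
We say that $(\mathrm B_t)$ holds if, for all such data, every principal divisor $P$ with
$$
P\le(1-y)D+y(K_B+\Theta)\qquad\text{and}\qquad P\le\bO+\bN^+
$$
satisfies $P\le\bO$.
\end{defn}

\begin{thm}\label{thm:barrier}
Property $(\mathrm B_t)$ holds for all $0<t<1$.
\end{thm}

In Section~\ref{sec:models} we assume the property for $t<\tau$ and construct models. In Section~\ref{sec:barrier} we use them to go beyond $\tau$.

\section{Construction of the models}\label{sec:models}

Throughout this section, let $\tau\le1$ and assume that $(\mathrm B_t)$ holds for all $0<t<\tau$. Fix an admissible triple $(X,B,\Theta)$, an ample divisor $H$ on $X$ and a number $0<s<\tau$. Let $E$ be either zero or a component of $B$ that is not contained in $\Bp(K_B+\Theta)$. If $E=0$, all conditions involving $E$ are void.

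\begin{prop}[Approximate minimal models]\label{prop:model}
For every $0<\varepsilon<1$ there exist a $\Q$-factorial model $Y$, a reduced divisor $\Delta$ and a big semiample divisor $\Phi$ on $Y$, and effective divisors $G\sim_\Q(1-\varepsilon)\Theta$ and $W\sim_\Q\varepsilon H$ on $X$, such that the following holds.
\begin{enumerate}
\item The pair $(Y,\Delta+G_Y)$ is dlt, and $K_B\le K_\Delta$ on $Y$.
\item We have $\Phi\ge K_\Delta+\Theta-sL_\Delta$ on $Y$.
\item We have $\Phi\le D_s+W$.
\item The divisor $E$ is a component of $\Delta$, and $W(E)=0$.
\end{enumerate}
\end{prop}

\begin{lem}\label{lem:contact}
We have $E\not\subseteq\Bp(D_t)$ for all $0<t<\tau$.
\end{lem}
\begin{proof}
The hypothesis on $E$ persists when $\Theta$ is slightly scaled down. It therefore suffices to show that $\sigma_E(D_t)=0$. Let $I$ be as in Lemma~\ref{lem:compare}, and choose $\Gamma\ge0$ with $\sO_X(-\Gamma)\subseteq I$ and $\Gamma(E)=0$. Take $y$ close to $1$ and set $t':=(1-y)t$. Then there is a principal divisor $P\le D_{t'}-t'\Gamma$ with equality at $E$. With $D=D_t$ in Definition~\ref{def:barrier}, Lemma~\ref{lem:compare} gives
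$$
P\le\bK+\Theta-t'\bL=\bO+(1-y)\bN .
$$
Thus $P\le\bO$ by $(\mathrm B_t)$. At $E$, this reads $D_t(E)\le\bQ(E)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
\emph{Step 1: Setup.} Choose $t\in(s,\tau)$, and set $y:=1-s/t$ and $\bQ:=\Env(D_t)$. Let $S$ be the sum of the prime divisors $F\not\subseteq B$ of $X$ with $\sigma_F(D_t)>0$. For $t$ close to $s$ we have $S\subseteq\Bp(D_s)$. We fix $t$ so close to $s$ that $yS$ is bounded by a member of $|\frac\varepsilon2H|_\Q$ not containing $E$. Note that
\begin{equation}\label{eq:S}
\Env(D_t+S)=\bQ .
\end{equation}
Indeed, there is a fixed $\lambda>0$ such that $\lambda P+(1-\lambda)P'\le D_t$ for all principal $P\le D_t+S$ and $P'\le D_t$. Taking the supremum over $P'$ gives $P\le\bQ$.

Call a prime divisor \emph{free} if it lies on $X$ and is not contained in $B+S$. Let $\bK^\circ$ and $\bL^\circ$ agree with $K_B$ and $L_B$ at free divisors, and with $\bK$ and $\bL$ at all others. In this proof, a \emph{resolution} is a smooth model $X'$ over $X$ whose non-free divisors form an snc divisor $\Delta'$. The traces of $\bK^\circ$ and $\bL^\circ$ on $X'$ are $K_{\Delta'}$ and $L_{\Delta'}$. Both $K_B$ and $K_{\Delta'}$ are at most $\bK^\circ$. Set
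$$
\bO^\circ:=(1-y)\bQ+y(\bK^\circ+\Theta),\qquad\bN^\circ:=\bK^\circ+\Theta-t\bL^\circ-\bQ .
$$
Then $\bN^\circ$ vanishes at $E$ and at all free divisors, and $\bO^\circ\le D_s+yS$ on $X$.

\emph{Step 2: Error terms.} Let $\eta>0$ be small. Write $\bR\lesssim\eta$ if $\bR\le W$ for an effective divisor $W\sim_\Q c\eta H$ on $X$ with $W(E)=0$. The constant $c>0$ may depend on the data of Step~1, but not on $\eta$. If $R$ is $\Q$-Cartier on some model and $R(E)=0$, then $\delta R\lesssim\eta$ for all sufficiently small $\delta>0$.

Given such a divisor $W$, there are a number $\lambda=c'\eta<1$ and a principal divisor $P_0$ with
\begin{equation}\label{eq:deep}
P_0+(1+1/\lambda)W\le\bO^\circ,\qquad P_0(E)=D_s(E).
\end{equation}
To see this, take $c'$ so large that $K_B+\Theta-\frac2{\lambda y}W$ is big and its augmented base locus does not contain $E$. Choose principal divisors $P_1\le D_t$ and $P_2\le K_B+\Theta-\frac{2}{\lambda y}W$ with equality at $E$, using Lemma~\ref{lem:contact}. Set $P_0:=(1-y)P_1+yP_2$.

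The divisor $U:=D_s+yS-P_0$ is effective, has a fixed class, and $U(E)=0$. Hence $\lambda U\lesssim\eta$. Now let $\bR$ be a b-divisor with $\bR\ge\bO^\circ-W$ and $\bR(E)=D_s(E)$. By \eqref{eq:deep},
\begin{equation}\label{eq:inside}
P_0+W/\lambda\le\bR .
\end{equation}
So if the trace of $\bR$ on a resolution is a divisor, it is big and its augmented base locus does not contain $E$. Further, if $P\le\bO^\circ$ is principal, then $(1-\lambda)P+\lambda P_0\le\bR$ and $P-P_0\le U$. Therefore
\begin{equation}\label{eq:stable}
\Env(\bO^\circ)-\Env(\bR)\lesssim\eta .
\end{equation}

\emph{Step 3: A $\Q$-Cartier lower bound for $\bN^\circ$.} By Lemma~\ref{lem:approx}, there is a semiample $Q_1$ with $0\le\bQ-Q_1\le W_1\lesssim\eta$, where $W_1$ is a divisor on $X$. Set $\bO_1:=(1-y)Q_1+y(\bK^\circ+\Theta)$. Its envelope is that of its trace on any resolution carrying $Q_1$. By Lemma~\ref{lem:approx} and \eqref{eq:stable}, there is a semiample $\Phi_1\le\bO_1$ with
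\begin{equation}\label{eq:Phi1}
\Env(\bO^\circ)-\Phi_1\lesssim\eta .
\end{equation}
Let $(X',\Delta')$ be a resolution carrying $Q_1$ and $\Phi_1$, and set $\mathbf A:=\bK^\circ-K_{\Delta'}\ge0$. Restricting $\Phi_1\le\bO_1$ to $X'$ and pulling back, we find $\Phi_1\le\bO_1-y\mathbf A$. Hence
\begin{equation}\label{eq:A}
y\mathbf A\le\bO^\circ-\Phi_1 .
\end{equation}
Let $I'$ be the ideal of Lemma~\ref{lem:compare} for $(X',\Delta')$, and set
$$
\psi:=K_{\Delta'}+\Theta-t(L_{\Delta'}+\ord I')-Q_1-W_1 .
$$
This is a $\Q$-Cartier divisor on some resolution $(X'',\Delta'')$. Lemma~\ref{lem:compare} gives
\begin{equation}\label{eq:psi}
\psi\le\bN^\circ\le\psi+\mathbf A+W_1 .
\end{equation}
In particular, $\psi(E)=0$.

\emph{Step 4: Construction of $Y$.} Let $\Gamma\ge0$ be an exceptional divisor of $X''\to X$ such that $-\Gamma$ is relatively ample. We scale it so that $\Gamma\lesssim\eta$, that $\eta\Theta-\Gamma$ is ample, and that $(X'',\Delta'',\Theta-\Gamma)$ is admissible. Set $\Theta':=\Theta-\Gamma$ and $\psi':=\psi-\Gamma$. Next, choose $0<\rho<1-y$ so small that $\pm\rho\psi'\lesssim\eta$ and that $y(\eta\Theta-\Gamma)+\rho\psi'$ is ample.

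By Lemma~\ref{lem:approx}, there is a semiample $Q_2\le\bQ$ with $(\bQ-Q_2)/\rho\lesssim\eta$. It lives on a resolution $(X_2,\Delta_2)$ over $X''$. Choose $\Gamma_2\ge0$ on $X_2$, exceptional over $X''$, such that $\Gamma_2/\rho\lesssim\eta$ and such that
$$
T:=(1-y)Q_2+y\Theta'+\rho\psi'-\Gamma_2
$$
is the sum of $y(1-\eta)\Theta$ and an ample divisor on $X_2$. Set $\bO':=\bO^\circ-y\Gamma$ and $\bO_2:=T+y\bK^\circ$. Then
\begin{equation}\label{eq:O2}
\bO_2=\bO'+\rho(\psi'-\mathbf e)\quad\text{with}\quad0\le\mathbf e\lesssim\eta,\qquad\text{and}\qquad\bO^\circ-\bO_2\lesssim\eta .
\end{equation}
By \eqref{eq:inside}, the divisor $K_{\Delta_2}+T/y$ is big and its augmented base locus does not contain $E$. Write $T/y\sim_\Q G+G'$, where $G\in|(1-\eta)\Theta|_\Q$ and the ample divisor $G'$ are general, with small coefficients. Remark~\ref{rem:mmp} gives a minimal model $Y$ of $(X_2,\Delta_2+G+G')$ on which $E$ is not contracted. Let $\Delta$ be the transform of $\Delta_2$. Then (1) holds, after scaling $G$ down, provided that $\eta\le\varepsilon$. Moreover, $\Psi:=\Env(\bO_2)$ is a big semiample divisor on $Y$, and
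\begin{equation}\label{eq:contact}
\Psi=\bO_2\quad\text{on }Y .
\end{equation}

\emph{Step 5: Application of the barrier property.} Let $D''$ be the sum of $D_t+S$ and a large exceptional divisor on $X''$, so that $D''\ge K_{\Delta''}+\Theta'-tL_{\Delta''}$. By \eqref{eq:S}, $\Env(D'')=\bQ$. We apply $(\mathrm B_t)$ to $(X'',\Delta'',\Theta')$, to $D''$ and to $y$. At non-free divisors, the b-divisors $\bO$ and $\bN$ of Definition~\ref{def:barrier} equal $\bO'$ and $\bN^\circ-\Gamma$. At free divisors, $\bO\geq\bO'$.

Let $P\le\Psi$ be principal, so that $P\le\bO'+\rho\psi'$. By \eqref{eq:psi}, we have $\psi'\le\bN^\circ-\Gamma$. This gives $P\le\bO'$ at free divisors, and $P\le\bO+\bN^+$ everywhere. On $X''$ we also have $\psi'\le D''-\bQ$. Since $\rho<1-y$, it follows that $P\le(1-y)D''+y(K_{\Delta''}+\Theta')$. Property $(\mathrm B_t)$ thus yields $P\le\bO'$ at non-free divisors as well. In summary,
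\begin{equation}\label{eq:below}
\Psi\le\bO'\le\bO^\circ .
\end{equation}
By \eqref{eq:O2}, \eqref{eq:contact} and \eqref{eq:below}, we have $\psi'\le\mathbf e$ on $Y$. Since $\Psi\le\Env(\bO^\circ)$, Inequality~\eqref{eq:A} gives
$$
y\mathbf A\le(\bO^\circ-\bO_2)+\bigl(\Env(\bO^\circ)-\Phi_1\bigr)\quad\text{on }Y .
$$
Together with \eqref{eq:Phi1} and \eqref{eq:psi}, these two estimates show that $\bN^\circ\lesssim\eta$ on $Y$.

\emph{Step 6: End of proof.} We have $\bK^\circ+\Theta-s\bL^\circ=\bO^\circ+(1-y)\bN^\circ$. Hence there is a divisor $W_2$ as in Step~2 with $\bO^\circ-\bO_2\le W_2$ and
$$
K_\Delta+\Theta-sL_\Delta\le\Psi+W_2\quad\text{on }Y .
$$
Take $\lambda$, $P_0$ and $U$ for this divisor. Since $P_0+W_2/\lambda$ is ample on $X$, Inequality~\eqref{eq:inside} implies that $P_0+W_2/\lambda\le\Psi$. The big semiample divisor
$$
\Phi:=\Psi+\lambda(\Psi-P_0)
$$
on $Y$ is therefore at least $\Psi+W_2$, which proves (2). By \eqref{eq:below}, we have $\Phi\le D_s+yS+\lambda U$. This gives (3) and (4) once $\eta$ is small enough.
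\end{proof}

\begin{cor}[Persistence of restricted volumes]\label{cor:persist}
For every component $E$ of $B$, we have
$$
E\cdot\pp{D_s}\ge(1-s)^{n-1}\,E\cdot\pp{(K_B+\Theta)}.
$$
\end{cor}
\begin{proof}
We may assume that $E\not\subseteq\Bp(K_B+\Theta)$. Apply Proposition~\ref{prop:model} with $\varepsilon$ small, view $E$ as a divisor on $Y$, and set $\Lambda:=K_\Delta+G_Y$. By (1), sections of multiples of $K_B+G$ are sections of multiples of $\Lambda$, with the same order along $E$. Thus
$$
\vol(\Lambda|_E)\ge\vol_{X|E}\bigl(K_B+(1-\varepsilon)\Theta\bigr)>0 .
$$
By Corollary~\ref{cor:boundary}, $(\Lambda-L_\Delta)|_E$ is pseudo-effective. By (4), both (2) and (3) are equalities at $E$. Since
$$
K_\Delta+\Theta_Y-sL_\Delta\sim_\Q(1-s)\Lambda+s(\Lambda-L_\Delta)+\tfrac{\varepsilon}{1-\varepsilon}G_Y,
$$
the class $\bigl(\Phi-(1-s)\Lambda\bigr)|_E$ is pseudo-effective. In particular, the birational morphism defined by $\Phi$ does not contract $E$. It follows that
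$$
\vol_{X|E}(D_s+W)\ge\vol_{Y|E}(\Phi)=\vol(\Phi|_E)\ge(1-s)^{n-1}\vol(\Lambda|_E).
$$
Now let $\varepsilon\to0$.
\end{proof}

\section{Proof of the barrier property}\label{sec:barrier}

\subsection{Setup}

Fix $t$, $(X,B,\Theta)$ and $D$ as in Definition~\ref{def:barrier}, and an ample divisor $H$ on $X$. Let $S$ be the divisorial part of the stable base locus of $D$. The index $j$ runs through the large factorials.

Let $X_j\to X$ be a log resolution of $|jD|$ and $B+S$. Let $\Delta_j$ be the reduced divisor formed by the exceptional divisors and the strict transform of $B+S$. Take $M_j$ as in Lemma~\ref{lem:approx}, and an effective ample divisor $A_j$ on $X_j$ such that $H/j-A_j$ is big. Consider the following divisors on $X_j$:
\begin{gather*}
Q_j:=M_j+A_j,\qquad N_j:=K_{\Delta_j}+\Theta-tL_{\Delta_j}-Q_j,\\
O_j(y):=(1-y)Q_j+y(K_{\Delta_j}+\Theta)=Q_j+y(tL_{\Delta_j}+N_j).
\end{gather*}
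Write $N_j=N_j^+-N_j^-$, with effective divisors on $X_j$ that have no common component. Away from $\Delta_j$ we have $M_j=D\ge D_t$, so $N_j^+$ is supported on $\Delta_j$. The volume of $O_j(y)$ is at least $(1-y)^nM_j^n$. Pushing forward to $X$ shows that it is bounded above, independently of $j$ and $y$. We study the continuous functions
$$
h_j(y):=N_j^+\cdot\pp{O_j(y)},\qquad0<y<1 .
$$

\begin{lem}\label{lem:enough}
If $h_j(y)\to0$, then the conclusion of Definition~\ref{def:barrier} holds for $y$.
\end{lem}
\begin{proof}
Let $P$ be as in the definition and $W$ as in Lemma~\ref{lem:approx}. Set $O_j:=O_j(y)$ and $R_j:=O_j+N_j^++A_j+W/j$. At the components of $\Delta_j$, we have $\bO\le O_j+W/j$ and $\bN\le N_j+A_j$. At the other prime divisors of $X_j$, the first condition on $P$ gives $P\le O_j$. Hence $P\le R_j$.

By concavity, $\vol(O_j+N_j^+)-\vol(O_j)\to0$. Moreover, $O_j-c_0H$ is pseudo-effective for some $c_0>0$ independent of $j$, while the class of $A_j+W/j$ is bounded by a constant multiple of $H/j$. It follows that $\vol(R_j)-\vol(O_j)\to0$.

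Suppose that $P(F)>\bO(F)+2\delta$ for some $F$ and some $\delta>0$. Since $A_j(F)\to0$, every principal $P'\le O_j$ satisfies $P'(F)\le P(F)-\delta$ when $j$ is large. Consider the Okounkov body of $R_j$ for a flag that starts with $F$, \cite{LM09}. Its width in the first coordinate is bounded by a number $w>\delta$ independent of $j$, because the classes of the push-forwards of the $R_j$ to $X$ are bounded. The homothety with ratio $\delta/(2w)$, centered at the point given by $P$, maps the body to a part of itself that misses the sub-body given by $O_j$. Therefore $\vol(R_j)-\vol(O_j)\ge(\delta/2w)^n\vol(R_j)$, a contradiction.
\end{proof}

\subsection{The initial estimate}

\begin{lem}\label{lem:initial}
There are a constant $c$ and numbers $\varepsilon_j\to0$ such that $h_j(y)\le cy+\varepsilon_j/y$ for all $0<y<1$.
\end{lem}
\begin{proof}
Set $Z_j:=(D-M_j)+(K_{\Delta_j}-K_B)\ge0$ and $C:=K_B+\Theta-D$. Since $L_{\Delta_j}\ge L_B$, we have $N_j^+\le Z_j$. Also,
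$$
O_j(y)=M_j+(1-y)A_j+yC+yZ_j .
$$
Choose $0<u_0<1$ such that $K_B+\Theta-u_0D$ is big. Then $O_j(y)-u_0yZ_j$ is big, so $h_j(y)\le\vol(O_j(y))/(u_0y)$. It thus suffices to treat $y\le y_0$, for a fixed small $y_0$.

Let $a:=C\cdot\pp D$. By \cite[Cor.~3.4]{BFJ}, there is a constant $c_1$, independent of $j$, with
$$
\vol(M_j+uC)\ge M_j^n+nu\,C\cdot M_j^{n-1}-c_1u^2\qquad\text{for }|u|\le1 .
$$
The left side is at most $\vol(D+uC)$, and $M_j^n\to\vol(D)$. Using both signs of $u$, we see that $C\cdot M_j^{n-1}\to a$. Thus
$$
\vol\bigl(O_j(y)-yZ_j\bigr)\ge\vol(D)+nay-c_1y^2-o(1).
$$
Here and below, $o(1)$ tends to zero as $j\to\infty$, uniformly in $y$. For an upper bound, push forward to $X$ and use concavity together with $S\cdot\pp D=0$:
$$
\vol\bigl(O_j(y)\bigr)\le\vol\bigl(D+y(C+S)+H/j\bigr)\le\vol(D)+nay+c_2y^2+o(1).
$$
Finally, concavity of $\vol^{1/n}$ in the direction $Z_j$ gives
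$$
y\,h_j(y)\le y\,Z_j\cdot\pp{O_j(y)}\le\vol\bigl(O_j(y)\bigr)-\vol\bigl(O_j(y)-yZ_j\bigr).
$$
The claim follows.
\end{proof}

Set $h(y):=\limsup_jh_j(y)$, so that $h(y)\le cy$. By Lemma~\ref{lem:enough}, we need to show that $h=0$.

\subsection{Growth estimates}

\begin{lem}[Small values of $t$]\label{lem:base}
If $t<1/(n-1)$, then $h=0$.
\end{lem}
\begin{proof}
Fix $0<y_1<y_2<1$. We have $O_j(y)/y=K_{\Delta_j}+\Theta+\frac{1-y}yQ_j$. Run the minimal model program for $O_j(y_2)$ with scaling of $Q_j$, as in Remark~\ref{rem:mmp}. It divides $[y_1,y_2]$ into finitely many intervals. On the interior of each, there is a fixed $\Q$-factorial model $Y$ on which the transform $\Phi$ of $O_j(y)$ is nef. Moreover $\Phi\sim_\Q y(K_\Delta+G)$, where $\Delta$ is the transform of $\Delta_j$ and $(Y,\Delta+G)$ is dlt. Writing $N^\pm$ for the transforms of $N_j^\pm$, we have $h_j=N^+\cdot\Phi^{n-1}$ and
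$$
h_j'=(n-1)\,N^+\cdot(tL_\Delta+N^+-N^-)\cdot\Phi^{n-2}.
$$
Corollary~\ref{cor:boundary}, applied to each component of $N^+$, gives $N^+\cdot L_\Delta\cdot\Phi^{n-2}\le h_j/y$. The Hodge index theorem gives $(N^+)^2\cdot\Phi^{n-2}\le h_j^2/\Phi^n$, and $N^+\cdot N^-\cdot\Phi^{n-2}\ge0$. By Lemma~\ref{lem:initial}, for large $j$ we obtain
$$
h_j'\le\Bigl(\frac{t(n-1)}y+c_3\Bigr)h_j\qquad\text{on }[y_1,y_2],
$$
away from finitely many points, with $c_3$ independent of $j$ and $y_1$. Integration yields
$$
h(y_2)\le e^{c_3}(y_2/y_1)^{t(n-1)}\,cy_1 .
$$
Now let $y_1\to0$.
\end{proof}

\begin{lem}[Increasing $t$]\label{lem:step}
Let $0<s<\tau\le1$, and assume that $(\mathrm B_{t'})$ holds for all $t'<\tau$. If $\kappa:=1-s/t$ satisfies $0<\kappa<(1-s)^{n-1}$, then $h=0$.
\end{lem}
\begin{proof}
Set $u:=(1-\kappa)y$. Then
$$
O_j(y)-ysL_{\Delta_j}=O_j(\kappa y)+uN_j .
$$
Apply Corollary~\ref{cor:persist} to the admissible triple $(X_j,\Delta_j,\Theta+\frac{1-y}yQ_j)$ and to each component of $N_j^+$. Adding $uN_j^-$ does not decrease the restricted volumes along these components. Hence
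$$
(1-s)^{n-1}h_j(y)\le N_j^+\cdot\pp{(O_j(\kappa y)+uN_j^+)}.
$$
By concavity of $\vol^{1/n}$ in the direction $N_j^+$, the right side is at most
$$
h_j(\kappa y)\Bigl(1+\frac{u\,h_j(\kappa y)}{\vol O_j(\kappa y)}\Bigr)^{n-1}.
$$
Consequently, $h(y)\le(1-s)^{1-n}e^{c_4y}\,h(\kappa y)$ for a constant $c_4$. Iterating $k$ times, we get
$$
h(y)\le e^{c_4/(1-\kappa)}\bigl((1-s)^{1-n}\kappa\bigr)^k\,cy ,
$$
which tends to zero as $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Let $\tau\le1$ be the largest real number such that $(\mathrm B_t)$ holds for all $t<\tau$. By Lemmas~\ref{lem:enough} and \ref{lem:base}, we have $\tau\ge1/(n-1)$. For any $s<\tau$, Lemma~\ref{lem:step} gives $(\mathrm B_t)$ whenever $t<1$ and
$$
s<t<\frac s{1-(1-s)^{n-1}} .
$$
If $\tau<1$, the upper bound exceeds $\tau$ for $s$ close to $\tau$. Hence $\tau=1$.
\end{proof}

Proposition~\ref{prop:model} therefore holds unconditionally, for every $0<s<1$.

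\part{PROOF OF THE CONJECTURE}\label{P3}

\section{A numerical form of Bogomolov--Sommese vanishing}

The next proof combines two known techniques. The first is Popovici's use of Yau's theorem and the Cauchy--Schwarz inequality within a Hahn--Banach argument, \cite{Pop16}, which builds on work of Lamari, Chiose and Xiao. The second is Demailly's integration by parts for twisted forms, \cite{Dem02}.

\begin{prop}\label{prop:BS}
Let $(Z,\Delta)$ be a log smooth projective pair of dimension $m$, with $\Delta$ reduced. Let $\sO_Z(L)\subseteq\Omega^r_Z(\log\Delta)$ be invertible, where $r<m$. If $P$ and $M$ are nef divisors with $P-M\le L$, then
$$
(m-r)\,P^m\le m\,M\cdot P^{m-1}.
$$
\end{prop}
\begin{proof}
Set $k:=m-r$ and suppose that the inequality fails. Adding the same small ample divisor to $P$ and $M$, we may assume that both are ample. Take a Kawamata cover $\gamma$ with $\gamma^*\Delta=q\Delta'$ and $q\gg0$, \cite[Prop.~4.1.12]{Laz}. Then $\sO(\gamma^*L-\Delta')$ is a subsheaf of $\Omega^r$. Replacing $M$ by $M+\Delta/q$ and passing to the cover, we may assume that $\Delta=0$ and
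$$
0<c:=m\,M\cdot P^{m-1}/P^m<k .
$$
Fix a K\"ahler form $\mu\in c_1(M)$. We use it to view real forms $w$ and $G$ of types $(1,1)$ and $(m-1,m-1)$ as Hermitian endomorphisms, with $w\wedge G=\tr(wG)\,\mu^m$. Let $\mathcal C$ be the convex set of smooth positive $(1,1)$-forms $w$ with $\tr(w^{-1})\le c$.

\emph{Step 1: The weak closure of $\mathcal C$ contains a closed positive current $T\in c_1(P)$.} The closed positive currents in $c_1(P)$ form a compact convex set. If the claim is false, Hahn--Banach gives a smooth form $G$ with
$$
\sup_T\int T\wedge G<\inf_{w\in\mathcal C}\int w\wedge G .
$$
Since $\mathcal C$ is stable under adding positive forms, $G\ge0$. After adding a small multiple of $\mu^{m-1}$, we may assume that $G>0$. Set $g:=\tr(G^{1/2})$. The choice $w=(g/c)\,G^{-1/2}$ shows that the infimum is at most $\frac1c\int g^2\mu^m$.

By \cite{Yau78}, there is a K\"ahler form $\chi\in c_1(P)$ such that $\chi^m$ is a constant multiple of $g^2\mu^m$. Pointwise, $\tr(\chi G)\tr(\chi^{-1})\ge g^2$. The Cauchy--Schwarz inequality therefore gives
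$$
\int\chi\wedge G\cdot\int\tr(\chi^{-1})\,\chi^m\ge P^m\int g^2\mu^m .
$$
The second integral on the left equals $cP^m$. Thus $\int\chi\wedge G\ge\frac1c\int g^2\mu^m$, a contradiction.

\emph{Step 2: Integration by parts.} Let $\zeta$ be a local generator of $\sO_Z(L)\subseteq\Omega_Z^r$, and set $\Sigma:=i^{r^2}\zeta\wedge\bar\zeta$. Any $k$ eigenvalues of a form in $\mathcal C$ have sum at least $k^2/c$. Diagonalizing and passing to the limit, we find
\begin{equation}\label{eq:T}
T\wedge\Sigma\wedge\mu^{k-1}\ge(k/c)\,\Sigma\wedge\mu^k .
\end{equation}
Give $L$ a singular metric $|\zeta|^2=e^{-\varphi}$ with curvature $dd^c\varphi=T-\mu+[L-P+M]$. Then $e^\varphi\Sigma$ is a globally defined form with bounded coefficients. If $\varphi$ were smooth, we would have
$$
i\partial\bar\partial(e^\varphi\Sigma)=e^\varphi\bigl(i\partial\bar\partial\varphi\wedge\Sigma+i^{(r+1)^2}\beta\wedge\bar\beta\bigr),\qquad\beta:=\partial\zeta+\partial\varphi\wedge\zeta .
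$$
Locally, $\varphi$ is the sum of a smooth and a plurisubharmonic function. Regularize the latter by convolution. Its Hessians are then positive and converge almost everywhere to the absolutely continuous part of $T$. By Fatou's lemma and \eqref{eq:T},
$$
dd^c(e^\varphi\Sigma)\wedge\mu^{k-1}\ge(k/c-1)\,e^\varphi\Sigma\wedge\mu^k
$$
in the sense of distributions. The left side integrates to zero over $Z$, while the right side has positive integral. This is absurd.
\end{proof}

\section{Proof of Theorems~\ref*{thm:main} and \ref*{thm:mult}}

\subsection{Setup}

Both theorems are clear for $n=1$, so let $n\ge2$. Let $\xi$ be a non-zero rational section of $\sA$, fix $\omega$, and represent $K$ by $K_B$. Let $\widetilde X\to X$ be a log resolution, and let $\widetilde B$ be the sum of the strict transform of $B$ and the reduced exceptional divisor. Since $(X,B)$ is log canonical, $K_{\widetilde B}-K$ is effective and exceptional. Fix an effective ample divisor $H$ on $\widetilde X$, and numbers $s,\varepsilon\in(0,1)$. The triple $(\widetilde X,\widetilde B,\varepsilon H)$ is then admissible.

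Proposition~\ref{prop:model}, with $E=0$, gives a dlt pair $(Y,\Delta)$ and a semiample divisor $\Phi$ such that
\begin{equation}\label{eq:upper}
\Phi\le K_{\widetilde B}-sL_{\widetilde B}+\varepsilon H+W,\qquad 0\le W\sim_\Q\varepsilon H,
\end{equation}
and such that $K\le\Phi+sL_\Delta$ on $Y$. As $K$ is nef, the Negativity Lemma \cite[Lem.~3.39]{KM98} shows that the last inequality holds at all prime divisors. With Lemma~\ref{lem:ext}, we obtain
\begin{equation}\label{eq:lower}
K-\Phi\le sL_\Delta\le s\bL .
\end{equation}

\subsection{Proof of Theorem~\ref*{thm:main}}

By continuity and homogeneity, we may assume that the $H_i$ are very ample. Set $\alpha:=K^{m-1}\cdot H_1\cdots H_{n-m}$. Divisors that are exceptional over $X$ have degree zero on $\alpha$, and $c_1(\sA)\cdot\alpha\le L_B\cdot\alpha$. Thus \eqref{eq:upper} gives
\begin{equation}\label{eq:degree}
s\,c_1(\sA)\cdot\alpha\le K\cdot\alpha-\Phi\cdot\alpha+2\varepsilon H\cdot\alpha .
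\end{equation}

\subsubsection{Case: $r\ge m$}
We have $\Phi\cdot\alpha\ge0$. Letting $\varepsilon\to0$ and $s\to1$ in \eqref{eq:degree} proves the claim.

\subsubsection{Case: $r<m$}
Choose a smooth model $\widehat X$ over $\widetilde X$ and $Y$, with an snc divisor $\widehat\Delta$ that contains the strict transform of $\Delta$ and all divisors exceptional over $Y$. Lemma~\ref{lem:ext} gives $L_\Delta\le L_{\widehat\Delta}$. By \eqref{eq:lower}, we then have $(K-\Phi)/s\le L_{\widehat\Delta}$.

Let $Z\subseteq\widehat X$ be the intersection of the pull-backs of general members of the $|H_i|$. The pair $(Z,\widehat\Delta|_Z)$ is log smooth of dimension $m$. Its tangent space at a general point is a general $m$-plane, so $\xi$ does not restrict to zero on $Z$. We obtain an inclusion
$$
\sO_Z(L_{\widehat\Delta})\subseteq\Omega^r_Z(\log\widehat\Delta|_Z).
$$
Proposition~\ref{prop:BS}, with $P=K|_Z/s$ and $M=\Phi|_Z/s$, yields $\Phi\cdot\alpha\ge\frac{m-r}m\,K\cdot\alpha$. Inequality~\eqref{eq:degree} becomes
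$$
s\,c_1(\sA)\cdot\alpha\le\frac rm\,K\cdot\alpha+2\varepsilon H\cdot\alpha .
$$
Letting $\varepsilon\to0$ and $s\to1$ completes the proof. \qed

\subsection{Proof of Theorem~\ref*{thm:mult}}

Take $\widetilde X=X$. Since $\Phi$ is semiample, \eqref{eq:upper} and \eqref{eq:lower} show that
$$
\sigma_F(K-sL_B+2\varepsilon H)\le s(\bL-L_B)(F)+\varepsilon H(F)+W(F).
$$
For fixed $F$, the last two terms tend to zero with $\varepsilon$. The function $\sigma_F$ is lower semicontinuous on the pseudo-effective cone, \cite[Lem.~III.1.7]{Nak04}. Hence $\sigma_F(K-L_B)\le(\bL-L_B)(F)$. As $\sA\cong\sO_X(L_B)$, the right side is the logarithmic order of a local generator of $\sA$. \qed

\end{document}
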